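\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\ssi}{\subseteq_i}
\newcommand{\NP}{{\sf NP}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\bad}{\operatorname{bad}}
\newcommand{\cl}[2]{\langle #1\rangle_{#2}}

\title{Faster Algorithms for Induced Disjoint Paths and Connected Subgraphs on $H$-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Faster Algorithms for Induced Disjoint Paths and Connected Subgraphs}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In {\sc Induced Disjoint Connected Subgraphs} each of $k$ terminal sets must be joined by a connected subgraph, and no two of these subgraphs may meet or be linked by an edge. For terminal pairs this is {\sc Induced Disjoint Paths}. Martin, Paulusma, Smith and van Leeuwen classified both problems for $H$-free graphs, up to some open cases. We complete the classification of the first problem by solving the cases $H=sP_1+P_6$ in polynomial time. For terminal sets of bounded size and every linear forest~$H$, we lower the running time from $n^{O(\log^2 n)}$ to $n^{O(\log n)}$. It becomes polynomial if the clique number is bounded or if $H$ is an induced subgraph of $sP_5+P_7$. Our main tool is an $n^{O(d+1)}$-time algorithm for {\sc Max Weight Independent Set} on $P_t$-free graphs of VC-dimension~$d$. Thus, for every~$t$, that problem too is solvable in $n^{O(\log n)}$ time on $P_t$-free graphs, and in polynomial time on those of bounded clique number.
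\end{abstract}

\section{Introduction}\label{s-intro}

Linking terminal pairs by disjoint paths is a basic problem of algorithmic graph theory. If edges between different paths are forbidden as well, the problem is \NP-complete already for two pairs~\cite{Bi91,Fe89}. This led Martin, Paulusma, Smith and van Leeuwen~\cite{MPSV23} to study it, together with its extension to terminal sets, for {\it $H$-free} graphs, which are the graphs with no induced subgraph isomorphic to~$H$.

\medskip
\noindent
{\bf Our Focus.} We consider the graphs $H$ for which \cite{MPSV23} gives neither a polynomial-time algorithm nor a hardness proof. For most of them, the best known running time is inherited from {\sc Independent Set}, so we study that problem as well.

\medskip
\noindent
{\bf Terminology.} We write $P_t$ for the $t$-vertex path, $+$ for disjoint union, $sG$ for $s$ disjoint copies of $G$, and $H\ssi G$ if $H$ is an induced subgraph of~$G$. A {\it linear forest} is a graph whose components are paths. A vertex set is {\it connected} if it induces a non-empty connected graph. Two vertex sets are {\it anticomplete} if they are disjoint and no edge joins them.

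\begin{center}
\fbox{\parbox{0.95\textwidth}{
{\sc Induced Disjoint Connected Subgraphs}\\[1pt]
\begin{tabular}{rp{0.76\textwidth}}
{\it Instance:} & a graph $G$ and disjoint non-empty sets $Z_1,\ldots,Z_k$ of vertices, called {\it terminals}.\\
{\it Question:} & are there pairwise anticomplete connected sets $D^1,\ldots,D^k$ with $Z_i\subseteq D^i$ for every $i$?
\end{tabular}}}
\end{center}

\noindent
Such sets form a {\it solution}. If every $Z_i$ has size at most a fixed integer $\ell$, the problem is called {\sc Induced Disjoint Connected $\ell$-Subgraphs}. The case $\ell=2$ is {\sc Induced Disjoint Paths}. In {\sc Max Weight Independent Set} (MWIS) we seek a heaviest independent set in a graph with positive integer vertex weights.

A set $A$ of vertices is {\it shattered} if each of its subsets equals $N(v)\cap A$ for some vertex~$v$. The {\it VC-dimension} of a graph is the largest size of a shattered set. For an $n$-vertex graph it is at most $\log_2 n$.

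\subsection{Known Results}

The following two classifications are proved in~\cite{MPSV23}. First, for $\ell\geq 2$, {\sc Induced Disjoint Connected $\ell$-Subgraphs} on $H$-free graphs is \NP-complete if $H$ is not a linear forest. Otherwise it is solvable in $n^{O(\log^2 n)}$ time, and in polynomial time if $H\ssi sP_3+P_6$ for some~$s$. The cases $H=2P_4$ and $H=P_7$ are singled out there as open problems. Second, if $H$ is not of the form $sP_1+P_6$, then {\sc Induced Disjoint Connected Subgraphs} on $H$-free graphs is polynomial-time solvable when $H\ssi sP_1+P_3+P_4$ or $H\ssi sP_1+P_5$ for some~$s$, and \NP-complete in all other cases.

MWIS is polynomial-time solvable for $P_5$-free~\cite{LVV14}, $P_6$-free~\cite{GKPP22}, $sK_{1,3}$-free~\cite{BM18} and $(sK_{1,3}+P_5)$-free graphs~\cite{BLM25}. The same holds for $P_7$-free graphs of bounded clique number~\cite{CCKPR25}, and for $P_t$-free graphs that exclude a fixed induced biclique (see~\cite{CR26,HS26}). For all $P_t$-free graphs, Gartland and Lokshtanov~\cite{GL20} gave the first quasipolynomial-time algorithm. The best bound we are aware of is $n^{O(\log^2 n)}$, due to Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{PPR21}. Recently, the bound $n^{O(\log n)}$ was obtained for $sH$-free graphs whenever $H$ is connected and the $H$-free case is polynomial~\cite{GLMN26,NR26}.

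\subsection{Our Results}

Our first two results strengthen the two classifications above.

\begin{theorem}\label{t-ell}
Let $\ell\geq 2$ and let $H$ be a graph. If $H$ is not a linear forest, then {\sc Induced Disjoint Connected $\ell$-Subgraphs} is \NP-complete for $H$-free graphs. If $H$ is a linear forest, then for $H$-free graphs it can be solved
\begin{enumerate}
\item[(i)] in $n^{O(\log n)}$ time;
\item[(ii)] in polynomial time if the VC-dimension is bounded, and in particular if the clique number is bounded;
\item[(iii)] in polynomial time if $H\ssi sP_5+P_7$ for some $s\geq 0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t-sets}
Let $H$ be a graph. If $H\ssi sP_1+P_3+P_4$ or $H\ssi sP_1+P_6$ for some $s\geq 0$, then {\sc Induced Disjoint Connected Subgraphs} is polynomial-time solvable for $H$-free graphs. For every other $H$ it is \NP-complete.
\end{theorem}

\noindent
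Parts (i) and (ii) of Theorem~\ref{t-ell} rest on our third result.

\begin{theorem}\label{t-mwis}
For every fixed $t$, MWIS can be solved in $n^{O(d+1)}$ time for $P_t$-free graphs of VC-dimension~$d$. In particular, it can be solved in $n^{O(\log n)}$ time for all $P_t$-free graphs, and in polynomial time for $P_t$-free graphs of bounded clique number.
\end{theorem}

\noindent
{\bf Comparison.} Theorem~\ref{t-sets} has no open cases, and Theorem~\ref{t-ell}(iii) settles both $2P_4$ and~$P_7$. Theorem~\ref{t-mwis} removes a logarithmic factor from the exponent in~\cite{PPR21}, and it extends the MWIS result of~\cite{CCKPR25} from $t=7$ to every~$t$. The hardness statements, and the case $sP_1+P_3+P_4$, are taken from~\cite{MPSV23}. We do not obtain polynomial time for all linear forests in Theorem~\ref{t-ell}.

\medskip
\noindent
{\bf Paper Outline.} Section~\ref{s-pre} collects our tools. Section~\ref{s-alg} contains three algorithms, which can be read independently of each other. We derive the theorems in Section~\ref{s-proofs} and discuss what is left open in Section~\ref{s-con}.

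\section{Preliminaries}\label{s-pre}

For a vertex set $X$, let $N(X)$ be the set of vertices outside $X$ with a neighbour in~$X$, and let $N[X]=X\cup N(X)$. We identify edges, paths and components with their vertex sets. The {\it components of $X$} are those of the subgraph induced by~$X$.

In MWIS we replace the weight $w(v_i)$ of the $i$-th vertex by $2^nw(v_i)+2^{i-1}$. Then distinct sets have distinct weights, so each vertex set $X$ has a unique heaviest independent subset $\opt(X)$. Running times omit a polynomial factor in the bit length of the weights. We often use the following exchange argument.
\begin{equation}\label{e-local}
\text{If $I=\opt(X)$, $D\subseteq X$ and $N(D)\cap I=\emptyset$, then $I\cap D=\opt(D)$.}
\end{equation}

The vertices of the {\it blob graph} $G^\circ$ are the connected sets of~$G$. Two of them are adjacent unless they are anticomplete.

\begin{lemma}[\cite{PPR22}]\label{l-blob}
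If $H$ is a linear forest and $G$ is $H$-free, then $G^\circ$ is $H$-free.
\end{lemma}

\begin{lemma}\label{l-chain}
Let $t\geq 4$ and let $Y_1,\ldots,Y_t$ be connected sets of size at least~$2$ in a graph~$G$. Suppose that consecutive sets intersect, and that no edge has one end in $Y_i$ and the other in $Y_j$ when $|i-j|\geq 2$. Then $P_t\ssi G$.
\end{lemma}

\begin{proof}
Every vertex of $Y_i$ has a neighbour in $Y_i$, so non-consecutive sets are disjoint. Hence the sets induce a $P_t$ in $G^\circ$, and Lemma~\ref{l-blob} applies. \qed
\end{proof}

\noindent
We need two known theorems. The first is the $\varepsilon$-approximation theorem, stated for neighbourhoods.

\begin{theorem}[\cite{LLS01,VC71}]\label{t-vc}
For every $\varepsilon>0$ there is an integer $c_\varepsilon$ with the following property. Let $\omega$ be a probability distribution on the vertices of a graph of VC-dimension~$d$. Then there is a sequence of $c_\varepsilon(d+1)$ vertices such that, for every vertex~$v$, the fraction of its terms in $N(v)$ differs from $\omega(N(v))$ by at most~$\varepsilon$.
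\end{theorem}

\begin{theorem}[\cite{Mi80,NT01}]\label{t-claw}
MWIS is polynomial-time solvable for $K_{1,3}$-free graphs.
\end{theorem}

\noindent
The next lemma is a routine use of Ramsey's theorem and Sauer's lemma~\cite{Sa72}.

\begin{lemma}\label{l-vc}
(i) The VC-dimension of a $P_t$-free graph is bounded in terms of $t$ and its clique number.
(ii) If $G$ has VC-dimension $d$ and $F$ is an induced subgraph of $G^\circ$ on sets of size at most~$h$, then the VC-dimension of $F$ is bounded in terms of $d$ and~$h$.
\end{lemma}

\begin{proof}
(i) Assume $t\geq 4$. A very large shattered set contains a large independent set $\{a_1,a_2,\ldots\}$. For $i<j$, choose $b_{ij}$ whose neighbours in this set are exactly $a_i$ and~$a_j$. By Ramsey's theorem we may assume that $b_{ij}$ and $b_{i'j'}$ are adjacent for all $i<j<i'<j'$, or for none. In the first case $b_{12},b_{34},\ldots$ is a large clique. In the second case the sets $\{a_i,b_{i,i+1},a_{i+1}\}$ contradict Lemma~\ref{l-chain}.

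(ii) Let $A$ be a shattered set of size $a$ in~$F$, and let $W\subseteq V(G)$ be the union of its members. By Sauer's lemma, the sets $N_G(v)\cap W$ take at most $(ha+1)^d$ values, so the sets $N_G[v]\cap W$ take at most $(ha+1)^d+ha$ values. The neighbours in $A$ of a vertex $X\notin A$ of $F$ are determined by $N_G[X]\cap W$. Hence $2^a\leq a+((ha+1)^d+ha)^h$, which bounds~$a$. \qed
\end{proof}

Finally, for an instance $(G,Z_1,\ldots,Z_k)$, a {\it $Z_i$-set} is a connected set that contains $Z_i$ and is anticomplete to $Z_j$ for all $j\neq i$. A solution is a choice of pairwise anticomplete $Z_i$-sets, one for each~$i$.

\section{Algorithms}\label{s-alg}

\subsection{Independent Sets in $P_t$-Free Graphs}\label{s-mwis}

Throughout this subsection, $t\geq 4$ is fixed, $G=(V,E)$ is a weighted $P_t$-free graph, $I=\opt(V)$ and $\delta=1/(10t^5)$.

We will cut $G$ along sets that avoid the relevant part of $I$ and are described by $O(d+1)$ vertices. The main task is to show that a bounded number of such sets suffices at any one time. Dynamic programming over supersets of separators goes back to Abrishami et al.~\cite{ACPRT24}. Minimax and VC-dimension were combined for related purposes in~\cite{BLT14,MY16}. Lemma~\ref{l-wide} below plays a role similar to a hitting-versus-packing lemma of Hajebi and Spirkl~\cite{HS26} for graphs without large induced bicliques.

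Let $J$ be a non-empty subset of~$I$. A set $U\subseteq V$ is {\it $J$-small} if there is a probability distribution $\omega$ on $V$ with
\[
\omega(N(u))\geq \omega(N(x))+\delta\qquad\text{for all $u\in U$ and $x\in J$.}
\]
Such a set is disjoint from~$J$, and its subsets are $J$-small too. A random set $P$ of at most $t$ vertices is {\it $J$-wide} if there is a probability distribution $\lambda$ on $J$ with
\[
\Pr[N(y)\cap P\neq\emptyset]\leq t\,\lambda(N(y))+t\delta\qquad\text{for all $y\in V$.}
\]
A mixture of $J$-wide random sets is $J$-wide. We regard a random vertex as a random set of size~$1$.

\begin{lemma}\label{l-wide}
Let $J$ and $J'$ be non-empty subsets of $I$.
\begin{enumerate}
\item[(i)] Let $\mathcal P$ be a family of non-empty sets of at most $t$ vertices. If no $J$-small set meets all members of $\mathcal P$, then there is a $J$-wide random member of~$\mathcal P$.
\item[(ii)] If $P$ is $J$-wide and $y$ has no neighbour in~$J$, then $y$ has a neighbour in $P$ with probability at most~$t\delta$.
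\item[(iii)] If $P$ is $J$-wide, $P'$ is $J'$-wide, and they are drawn independently, then some edge joins $P$ to $P'$ with probability at most $2t^3\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider the zero-sum game in which the maximizer picks $y\in V$, the minimizer picks $(P,x)\in\mathcal P\times J$, and the payoff is
\[
\mathbf 1[N(y)\cap P\neq\emptyset]-t\cdot\mathbf 1[xy\in E].
\]
Suppose that its value is at least~$t\delta$. Let $\omega$ be an optimal strategy of the maximizer, and let $\theta=\max_{x\in J}\omega(N(x))$. Every $P\in\mathcal P$ satisfies $\sum_{u\in P}\omega(N(u))\geq t\theta+t\delta$. So the $J$-small set $\{u : \omega(N(u))\geq\theta+\delta\}$ meets every member of~$\mathcal P$, a contradiction. Hence the value is below~$t\delta$. The two marginals of an optimal strategy of the minimizer then give the required $P$ and~$\lambda$.

(ii) In this case $\lambda(N(y))=0$.

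(iii) Let $\lambda$ be the distribution for~$P$. A union bound over $y\in P'$ shows that the probability is at most
\[
\mathbb E\sum_{y\in P'}\bigl(t\lambda(N(y))+t\delta\bigr)\;\leq\; t\sum_{x\in J}\lambda(x)\,\mathbb E\,|N(x)\cap P'|+t^2\delta .
\]
As $I$ is independent, no $x\in J$ has a neighbour in~$J'$. So $\mathbb E\,|N(x)\cap P'|\leq t^2\delta$ by~(ii), and the probability is at most $t^3\delta+t^2\delta$. \qed
\end{proof}

A {\it region} is a connected set $C$ with $N(C)\cap I=\emptyset$. Every region meets~$I$, as $I$ is a maximal independent set. A set is {\it small for $C$} if it is $(I\cap C)$-small. Let $\cost_C(U)$ be the least number of sets that are small for $C$ and together cover~$U$ (infinite if there is no such cover). We note two facts.
\begin{itemize}
\item If $C'\subseteq C$ are regions, then $\cost_{C'}(U)\leq\cost_C(U)$.
\item If $\cost_C(S)$ is finite, then every component of $C\setminus S$ is a region.
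\end{itemize}
We fix the constants
\[
r=t+1,\qquad b=6r,\qquad q=2rb^r,\qquad M=2^r(b+tq).
\]

\begin{lemma}\label{l-regions}
Suppose that some regions are declared {\em solved}, subject to three rules.
\begin{enumerate}
\item[\rm (S1)] Every one-vertex region is solved.
\item[\rm (S2)] Every region contained in a solved region is solved.
\item[\rm (S3)] A region $C$ is solved if $\cost_C(N(C))\leq M$ and there is a set $S$ with $\cost_C(S)\leq t$ such that all components of $C\setminus S$ are solved.
\end{enumerate}
Then every region is solved.
\end{lemma}

\begin{proof}
We first show how to split an unsolved region into two.

\medskip
\noindent
{\bf Claim 1.} {\it If $C$ is an unsolved region with $\cost_C(N(C))\leq M$, then there is a set $S$ with $\cost_C(S)\leq t$ such that at least two components of $C\setminus S$ are unsolved.}

\medskip
\noindent
Suppose not. In the proof of this claim, smallness and cost refer to~$C$. By (S3), for each $S$ of cost at most $t$ there is exactly one unsolved component $\beta(S)$ of $C\setminus S$. By (S1) it has at least two vertices. By (S2), $\beta(S')\subseteq\beta(S)$ whenever $S\subseteq S'$ and $S'$ has cost at most~$t$. Call a vertex {\it persistent} if it has a neighbour in $\beta(S)$ for every small set~$S$.

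We use the path argument of Gy\'arf\'as~\cite{Gy87} to show that $\beta(S)$ contains a persistent vertex for every small~$S$. Assume that it does not. Set $S_0=S$ and $\Omega_0=\beta(S)$, and pick $p_1\in\Omega_0$. Suppose that for some $i<t$ we have
\begin{itemize}
\item an induced path $p_1\cdots p_i$ in $\Omega_0$;
\item a set $S_{i-1}$ of cost at most~$i$; and
\item a connected set $\Omega_{i-1}$ with $\beta(S_{i-1})\subseteq\Omega_{i-1}\subseteq\Omega_0$, which contains a neighbour of $p_i$ and is anticomplete to $\{p_1,\ldots,p_{i-1}\}$.
\end{itemize}
As $p_i$ is not persistent, it has no neighbour in $\beta(S')$ for some small set~$S'$. Let $S_i=S_{i-1}\cup S'$. Then $\beta(S_i)$ contains no neighbour of~$p_i$. Being connected and of size at least~$2$, it does not contain $p_i$ either. Let $\Omega_i$ be the component of $\Omega_{i-1}\setminus N[p_i]$ that contains $\beta(S_i)$. As $\Omega_{i-1}$ is connected, some vertex $p_{i+1}\in\Omega_{i-1}\cap N(p_i)$ has a neighbour in~$\Omega_i$. The three properties now hold for $i+1$. We eventually obtain an induced~$P_t$, a contradiction.

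Hence no small set contains all persistent vertices. By Lemma~\ref{l-wide}(i) there is an $(I\cap C)$-wide random persistent vertex. Let $g_0,\ldots,g_t$ be independent copies of it.

For persistent vertices $g$ and $g'$, consider the paths on at most $t$ vertices that contain a neighbour of $g$ and a neighbour of~$g'$. No small set $S$ meets all of them, since a shortest such path in $\beta(S)$ avoids~$S$. So there is an $(I\cap C)$-wide random path of this kind. For $i=1,\ldots,t$, draw such a path $Q_i$ for the pair $(g_{i-1},g_i)$, using fresh randomness. As a mixture, $Q_i$ is itself $(I\cap C)$-wide.

Let $Y_i=\{g_{i-1},g_i\}\cup Q_i$. If $|i-j|\geq 2$, then the triples $(g_{i-1},Q_i,g_i)$ and $(g_{j-1},Q_j,g_j)$ are stochastically independent. By Lemma~\ref{l-wide}(iii), an edge joins $Y_i$ to $Y_j$ with probability at most $9\cdot 2t^3\delta$. There are fewer than $t^2/2$ such pairs, and $9t^5\delta<1$. So some outcome contradicts Lemma~\ref{l-chain}. This proves Claim~1.

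\medskip
\noindent
Let $X\subseteq K$ be regions. A set of {\it guards} for $X$ in $K$ is a family of connected subsets of~$K$, each anticomplete to~$X$, such that every vertex of $N(X)\cap K$ has a neighbour in one of them. Let $\kappa_K(X)$ be the least size of such a family (infinite if there is none). For regions $X\subseteq C\subseteq K$ we have $\kappa_K(X)\leq\kappa_K(C)+\kappa_C(X)$.

\medskip
\noindent
{\bf Claim 2.} {\it Every unsolved region $C$ with $\cost_C(N(C))\leq M$ contains two anticomplete unsolved regions $X$ and $X'$ such that $N(X)\cap C=N(X')\cap C$, this set has $\cost_C$ at most~$t$, and}
\[
\kappa_K(X)+\kappa_K(X')\leq\kappa_K(C)+2\qquad\text{\it for every region $K\supseteq C$.}
\]

\noindent
Take $S$ and two unsolved components $D$ and $D'$ from Claim~1. Let $X$ be the component of $C\setminus N[D']$ that contains~$D$. Let $X'$ be the component of $C\setminus N[X]$ that contains~$D'$. Then $N(X)\cap C=N(X')\cap C\subseteq N(D')\cap C\subseteq S$. So $X$ and $X'$ are regions, and they are unsolved by~(S2).

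Take a smallest set of guards for $C$ in~$K$. Call a guard $B$ {\it linked} if there is a vertex $u_B\in K\cap N(B)\cap N(X')$ outside $N(X)$. Let $B^*$ be the union of $X'$ and all sets $B\cup\{u_B\}$ with $B$ linked. Then $B^*$ is connected and anticomplete to~$X$. So $B^*$ and the unlinked guards form a set of guards for $X$ in~$K$. If a vertex of $N(X')\cap K$ lies in~$C$ or has a neighbour in an unlinked guard, then it lies in~$N(X)$. So $X$ and the linked guards form a set of guards for $X'$ in~$K$. This proves Claim~2.

\medskip
\noindent
Now assume that some region is unsolved. By (S2), some component $C_0$ of $G$ is unsolved. For $j=1,\ldots,r$, let $m_j=2^{r-j}(b+tq)$, and choose an inclusion-wise minimal unsolved region $C_j\subseteq C_{j-1}$ with
\begin{equation}\label{e-min}
\kappa_{C_{j-1}}(C_j)\leq b\qquad\text{and}\qquad\cost_{C_j}\bigl(N(C_j)\cap C_{j-1}\bigr)\leq m_j.
\end{equation}
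This is possible, as $C_{j-1}$ itself qualifies. Fix a set $\mathcal B_j$ of at most $b$ guards for $C_j$ in~$C_{j-1}$. Every vertex of $N(C_r)$ lies in one of the sets $N(C_j)\cap C_{j-1}$, so
\[
\cost_{C_r}(N(C_r))\leq m_1+\cdots+m_r=M-b-tq.
\]
Starting from $C_r$, we use Claim~2 to replace one of the current regions by two, and we do this $q-1$ times. Each current region $X$ has $\cost_X(N(X)\cap C_r)\leq tq$, and hence $\cost_X(N(X))\leq M$, so Claim~2 always applies. We obtain $q$ pairwise anticomplete unsolved regions inside~$C_r$, which we call {\it pieces}.

For each~$j$, the values $\kappa_{C_{j-1}}(X)$ of the pieces sum to at most
\[
\kappa_{C_{j-1}}(C_r)+2q\leq rb+2q\leq 3q.
\]
Hence at most $3q/b=q/(2r)$ of these values exceed~$b$. It follows that at least $q/2=rb^r$ pieces $X$ satisfy $\kappa_{C_{j-1}}(X)\leq b$ for every~$j$.

Let $X$ be such a piece and let $1\leq j\leq r$. If $N(X)\cap N(B)$ were small for $X$ for all $B\in\mathcal B_j$, then
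\[
\cost_X\bigl(N(X)\cap C_{j-1}\bigr)\leq b+\sum_{i>j}m_i+tq=m_j.
\]
Thus $X$ would satisfy~(\ref{e-min}) in place of~$C_j$. As $X$ is a proper subset of~$C_j$, this contradicts the minimality of~$C_j$. So $N(X)\cap N(B)$ is not small for $X$ for some $B\in\mathcal B_j$. By the pigeonhole principle, there are distinct pieces $X_1,\ldots,X_r$ and guards $B_1\in\mathcal B_1,\ldots,B_r\in\mathcal B_r$ such that
\[
\text{$N(X_i)\cap N(B_j)$ is not small for $X_i$, for all $i$ and $j$.}
\]
Each $B_j$ lies in $C_{j-1}$ and is anticomplete to~$C_j$. So these $2r$ connected sets are pairwise anticomplete.

Let $A_0,\ldots,A_{t+1}$ be the first $t+2$ terms of $X_1,B_1,X_2,B_2,\ldots$. By Lemma~\ref{l-wide}(i), for $i=0,\ldots,t$ there is a random vertex $g_i\in N(A_i)\cap N(A_{i+1})$ that is $J_i$-wide for some $J_i\subseteq I\cap(A_i\cup A_{i+1})$. Draw these vertices independently. For $i=1,\ldots,t$, let $Q_i$ be a shortest path in $A_i$ from a neighbour of $g_{i-1}$ to a neighbour of~$g_i$, chosen as a function of these two vertices. Let $Y_i=\{g_{i-1},g_i\}\cup Q_i$.

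Suppose that $|i-j|\geq 2$. Then $Q_i$ and $Q_j$ are anticomplete. The path $Q_j$ has fewer than $t$ vertices, is stochastically independent of $(g_{i-1},g_i)$, and is anticomplete to $J_{i-1}\cup J_i$. The same holds with $i$ and $j$ exchanged. By Lemma~\ref{l-wide}(ii) and~(iii), an edge joins $Y_i$ to $Y_j$ with probability at most $4t^2\delta+8t^3\delta\leq 12t^3\delta$. As $6t^5\delta<1$, some outcome contradicts Lemma~\ref{l-chain}. \qed
\end{proof}

\noindent
The algorithm does not know~$I$, so it cannot recognize regions. It keeps a pool of independent sets and recombines them.

\begin{lemma}\label{l-pool}
If $G$ has VC-dimension~$d$, then $I$ can be found in $n^{O(d+1)}$ time.
\end{lemma}

\begin{proof}
We compute $d$ by brute force in $n^{O(d+1)}$ time and set $h=c_{\delta/3}(d+1)$, with $c_{\delta/3}$ from Theorem~\ref{t-vc}. A {\it threshold set} is given by a sequence of $h$ vertices and an integer $a\in\{0,\ldots,h+1\}$. It consists of the vertices adjacent to at least $a$ terms of the sequence. By Theorem~\ref{t-vc}, every $J$-small set is contained in a threshold set that is disjoint from~$J$. Let $\mathcal S$ be the family of all unions of at most $M$ threshold sets. Then $|\mathcal S|=n^{O(d+1)}$. If $C$ is a region and $\cost_C(U)\leq M$, then some member of $\mathcal S$ contains $U$ and avoids $I\cap C$.

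For each $R\in\mathcal S$ we store an independent set $L_R$ of $G-R$, initially a maximal one. In a {\it round} we do the following for all $R,R'\in\mathcal S$ and every component $D$ of $G-R$. For each component $D'$ of $D\setminus R'$, we select the heaviest of the sets $L_{R''}\cap D'$ with $R''\in\mathcal S$. The union of the selected sets is independent. If it is heavier than $L_R\cap D$, it replaces that part of~$L_R$. We perform $n|\mathcal S|+1$ rounds. Then we output, for each component $C$ of~$G$, the heaviest of the sets $L_R\cap C$. This takes $n^{O(d+1)}$ time.

Call $(R,D)$ {\it correct} if $D$ is a component of $G-R$, the set $D$ is a region, and $L_R\cap D=I\cap D$. By~(\ref{e-local}), a correct pair stays correct. There are at most $n|\mathcal S|$ pairs, so the set of correct pairs does not change during some round. Fix such a round. Declare a region $C$ solved if, for some $R\in\mathcal S$, every vertex of $I\cap C$ lies in a set $D$ with $(R,D)$ correct. In that case $I\cap C\subseteq L_R$ from this round onwards. We check the rules of Lemma~\ref{l-regions}.

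If $\{x\}$ is a region, then $x\in I$. The distribution concentrated on $x$ shows that $N(x)$ is $\{x\}$-small. So $\{x\}$ is a component of $G-R$ for some $R\in\mathcal S$, and $L_R$ contains $x$ from the start. This gives~(S1). Rule (S2) is immediate.

For (S3), choose $R,R'\in\mathcal S$ that avoid $I\cap C$ and satisfy $N(C)\subseteq R$ and $S\subseteq R'$. Let $D$ be a component of $G-R$ that meets $I\cap C$. Then $D\subseteq C$ and $N(D)\subseteq R\cap N[C]$, so $D$ is a region. Each component $D'$ of $D\setminus R'$ is a region inside a component of $C\setminus S$, and is therefore solved. By~(\ref{e-local}), the set selected for $D'$ is $I\cap D'$. So $(R,D)$ is correct at the end of the round, and hence throughout it. Thus $C$ is solved.

By Lemma~\ref{l-regions} every component of $G$ is solved, so the output is~$I$. \qed
\end{proof}

\subsection{Graphs Partitioned into Cliques}\label{s-cliques}

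In this subsection $F$ is a weighted graph with a given partition of its vertices into cliques, called {\it classes}. Induced subgraphs inherit the partition. A {\it cross edge} joins two different classes. A {\it cross path} is an induced path whose first and last edges are cross edges. It is an {\it anchor} if it has three vertices, and it is {\it long} if it has at least five. Of two consecutive edges of an induced path, at least one is a cross edge. So every long cross path contains one with at most six vertices.

Let $\mathcal F_s$ consist of those $F$ that do not contain $s$ anchors and a long cross path, all pairwise anticomplete. We will solve MWIS on~$\mathcal F_s$. If all classes are singletons, these are the $(sP_3+P_5)$-free graphs, which are covered by~\cite{BLM25}. In general, even a member of $\mathcal F_0$ may contain induced copies of~$P_6$.

A set is {\it clean} if it contains no anchor. The centre of an induced $K_{1,3}$ shares its class with at most one leaf. So clean sets induce $K_{1,3}$-free graphs, and by Theorem~\ref{t-claw} we can compute $\opt(K)$ for clean~$K$ in polynomial time. The next lemma adapts Farber's enumeration method~\cite{Fa89}, in the form developed by Lozin and Mosca~\cite{LM12} and Brandst\"adt and Mosca~\cite{BM18}.

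\begin{lemma}\label{l-enum}
Let $X\subseteq V(F)$. Suppose that for every anchor $Q\subseteq X$ we are given a family $\mathcal K_Q$ of clean subsets of $X\setminus N[Q]$. Then we can compute, in time polynomial in the size of $F$ and these families, a family $\mathcal K$ of clean subsets of $X$ with the following property. An independent set $J\subseteq X$ lies in a member of $\mathcal K$ provided that, for each anchor $Q\subseteq X$ meeting~$J$, the set $J\setminus N[Q]$ lies in a member of~$\mathcal K_Q$.
\end{lemma}

\begin{proof}
Write $X=\{v_1,\ldots,v_p\}$ and $X_i=\{v_1,\ldots,v_i\}$. Start with the family $\{\emptyset\}$. In step~$i$, first add $v_i$ to every member that stays clean when we do so. Then insert the set
\[
\bigl((K\setminus N[S])\cup S\bigr)\cap X_i
\]
for each $K\in\bigcup_Q\mathcal K_Q$ and each independent set $S\subseteq X$ of size at most~$5$. These sets are clean, as the vertices of $S$ are isolated in them. Let $\mathcal K$ be the final family.

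We show by induction that $J\cap X_i$ lies in a member after step~$i$. Let $K'$ be a member containing $J\cap X_{i-1}$ before the step. We may assume that $v_i\in J$ and that $K'\cup\{v_i\}$ contains an anchor~$Q$. This anchor contains~$v_i$. Since $K'$ induces a $K_{1,3}$-free graph, each of the other two vertices of $Q$ has at most two vertices of $J\cap X_{i-1}$ in its closed neighbourhood. So $S=J\cap X_i\cap N[Q]$ has size at most~$5$. The set inserted for this $S$ and a member $K\supseteq J\setminus N[Q]$ of $\mathcal K_Q$ contains $J\cap X_i$. \qed
\end{proof}

For a connected set~$D$, let $D^\times$ be the set of ends of cross edges inside~$D$. A vertex $y\notin D$ {\it splits} $D$ if it has a neighbour in $D$ and a non-neighbour in~$D^\times$. Such a vertex also splits every connected superset of $D$ that does not contain it.

\begin{lemma}\label{l-tail}
If $y$ splits~$D$, then $D\cup\{y\}$ contains an induced path on at least three vertices that starts at $y$ and ends with a cross edge. Hence, if $y$ splits two anticomplete connected sets $A$ and~$B$, then $A\cup B\cup\{y\}$ contains a long cross path.
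\end{lemma}

\begin{proof}
Let $aa'$ be a cross edge in $D$ with $a$ not adjacent to~$y$. If $a'$ is adjacent to~$y$, take $ya'a$. Otherwise let $y\cdots uc$ be a shortest path in $D\cup\{y\}$ from $y$ to $\{a,a'\}$, and write $\{a,a'\}=\{c,c'\}$. Note that $u\neq y$. If $uc$ is a cross edge, we are done. If not, take $y\cdots uc'$ when $u$ is adjacent to~$c'$, and $y\cdots ucc'$ when it is not. \qed
\end{proof}

Let $e$ and $f$ be anticomplete cross edges. Starting from~$f$, repeatedly add a vertex outside $N[e]$ that splits the current set, until no such vertex exists. Call the result $\cl{f}{e}$. It is connected and anticomplete to~$e$. By induction on this process, it is contained in every connected superset of $f$ that is split by no vertex outside~$N[e]$. In particular, it does not depend on the order of the additions.

\begin{lemma}\label{l-closure}
Let $F\in\mathcal F_0$ and $W=\cl{e}{e_0}$. If $f\subseteq W$ is a cross edge anticomplete to~$e$, then $\cl{f}{e}$ is a proper subset of~$W$.
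\end{lemma}

\begin{proof}
Let $B$ be the component of $W\setminus N[e]$ that contains~$f$. It suffices to show that no vertex $y\notin N[e]$ splits~$B$. Suppose that $y$ does. Then $y\notin W$, so $y$ splits~$W$, and hence $y\in N(e_0)$.

Let $A$ be the component of $W\setminus N[B]$ that contains~$e$. As $A$ is a proper subset of $\cl{e}{e_0}$, it is split by some $z\notin N[e_0]$. This vertex does not split~$W$, so $z\in W$, and therefore $z\in N(B)$. The vertex $y$ has no neighbour in~$A$, since otherwise it would split both $A$ and~$B$, contrary to Lemma~\ref{l-tail}.

Now concatenate three paths. The first is the path from Lemma~\ref{l-tail} for $z$ and~$A$, reversed. The second is a shortest path from $z$ to $y$ with interior in~$B$. The third is a cross edge from $y$ to $e_0$ if there is one. If there is none, then $y$ has exactly one neighbour in~$e_0$, and the third path goes from $y$ to that neighbour and then along~$e_0$. As $A$ is anticomplete to $B\cup\{y\}$ and $e_0$ is anticomplete to~$W$, the result is a long cross path, a contradiction. \qed
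\end{proof}

\begin{lemma}\label{l-f0}
MWIS is polynomial-time solvable on $\mathcal F_0$.
\end{lemma}

\begin{proof}
We compute $\opt(W)$ for $W=V(F)$ and for the $O(n^4)$ sets $W=\cl{f}{e}$, in order of increasing size. Fix $W$ and let $I=\opt(W)$. For a connected set~$D$, put $\bad(D)=D^\times\setminus\opt(D)$. This set contains an end of every cross edge in~$D$. Moreover,
\begin{equation}\label{e-bad}
\text{if $D\subseteq W$ and no vertex of $I$ splits $D$, then $I\cap\bad(D)=\emptyset$.}
\end{equation}
Indeed, if $I$ meets $D^\times$, then any vertex of $I\cap N(D)$ would split~$D$, so~(\ref{e-local}) applies.

If $W=V(F)$, let $X=W$. Otherwise write $W=\cl{f_0}{e_0}$. For each cross edge $e\subseteq W$ we have $\cl{e}{e_0}\subseteq W$, and no vertex of $W$ splits $\cl{e}{e_0}$. Obtain $X$ from $W$ by deleting $\bad(\cl{e}{e_0})$ for every such $e$ with $\cl{e}{e_0}\neq W$. Then $I\subseteq X$ by~(\ref{e-bad}), and every cross edge $e\subseteq X$ has $\cl{e}{e_0}=W$.

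In both cases, $\cl{f}{e}$ is a proper subset of $W$ for all anticomplete cross edges $e,f\subseteq X$. This is trivial in the first case, and it follows from Lemma~\ref{l-closure} in the second. So $\bad(\cl{f}{e})$ is already known.

For an anchor $Q\subseteq X$ and an edge $e$ of~$Q$, obtain $K_{Q,e}$ from $X\setminus N[Q]$ by deleting $\bad(\cl{f}{e})$ for all cross edges $f\subseteq X\setminus N[Q]$. This set contains no cross edge, so it is clean. Suppose that $e$ contains a vertex of~$I$. A vertex of $I$ that splits $\cl{f}{e}$ lies in $N(e)$, so it splits $e$ as well, which Lemma~\ref{l-tail} forbids. Hence $I\setminus N[Q]\subseteq K_{Q,e}$ by~(\ref{e-bad}).

We apply Lemma~\ref{l-enum}, where $\mathcal K_Q$ consists of the two sets $K_{Q,e}$. Some member of $\mathcal K$ contains~$I$, so $I$ is the heaviest of the sets $\opt(K)$ with $K\in\mathcal K$. \qed
\end{proof}

\begin{lemma}\label{l-fs}
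For every $s\geq 0$, MWIS is polynomial-time solvable on $\mathcal F_s$.
\end{lemma}

\begin{proof}
We use induction on~$s$, starting from Lemma~\ref{l-f0}. Let $s\geq 1$, $F\in\mathcal F_s$, $I=\opt(V(F))$ and $m=(3s+3)(3s+1)+1$.

For pairwise anticomplete anchors $Q_1,\ldots,Q_m$, let $Y$ be the set of vertices that lie in at most $3s+1$ of the sets $N[Q_j]$. Then $F[Y]\in\mathcal F_{s-1}$. Indeed, otherwise this fails on a set of at most $3s+3$ vertices of~$Y$, and such a set is anticomplete to some~$Q_j$, contrary to $F\in\mathcal F_s$. We compute $\opt(Y)$ for every such~$Y$. This finds $I$ unless the following holds, as we now assume.
\begin{quote}
$(*)$ For any $m$ pairwise anticomplete anchors $Q_1,\ldots,Q_m$, some vertex of $I$ lies in at least $3s+2$ of the sets $N[Q_j]$.
\end{quote}

We define families $\mathcal K_h(X)$ of clean subsets of $X\subseteq V(F)$. Let $\mathcal K_0(X)=\emptyset$. Let $\mathcal K_{h+1}(X)$ consist of the output of Lemma~\ref{l-enum} for the families $\mathcal K_Q=\mathcal K_h(X\setminus N[Q])$, together with the members of $\mathcal K_h(X\setminus N(T))$ for all $T\subseteq V(F)$ with $|T|\leq m+1$. For fixed $h$ this takes polynomial time. Call $X$ {\it $h$-good} if $I\cap X$ lies in a member of $\mathcal K_h(X)$. We have two rules.
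\begin{enumerate}
\item[(a)] If $T\subseteq I$, $|T|\leq m+1$ and $X\setminus N(T)$ is $h$-good, then $X$ is $(h+1)$-good.
\item[(b)] Let $j\geq 1$. Suppose that $X\setminus N[Q_1\cup\cdots\cup Q_j]$ is $h$-good whenever $Q_1,\ldots,Q_j$ are pairwise anticomplete anchors in $X$ that each meet~$I$. Then $X$ is $(h+j)$-good. In particular, $X$ is $j$-good if there are no such anchors.
\end{enumerate}
Rule (a) holds by definition, and $T=\emptyset$ shows that goodness is monotone in~$h$. Rule (b) follows from Lemma~\ref{l-enum} by induction on~$j$.

We claim that $X$ is $m$-good if $F[X]\in\mathcal F_0$. By~(b), we may assume that $X$ contains pairwise anticomplete anchors $Q_1,\ldots,Q_m$ and vertices $x_j\in Q_j\cap I$. Let $y\in I$ be given by~$(*)$, and let $T=\{x_1,\ldots,x_m,y\}$.

Suppose that $X\setminus N(T)$ contains $s$ pairwise anticomplete anchors, and let $W$ be their union. Then $W$ is anticomplete to~$T$. As $Q_j^\times=Q_j$, a vertex of $W$ that lies in two of the sets $N[Q_j]$ would split both anchors. By Lemma~\ref{l-tail}, this contradicts $F[X]\in\mathcal F_0$. So $W$ is anticomplete to all but at most $3s$ of the~$Q_j$. Hence $y$ has neighbours in two anchors $Q_i$ and $Q_j$ that are anticomplete to~$W$. It splits both, because it is adjacent to neither $x_i$ nor~$x_j$. Lemma~\ref{l-tail} now gives a long cross path anticomplete to~$W$, contrary to $F\in\mathcal F_s$. So $X\setminus N(T)$ is $s$-good by~(b), and $X$ is $(s+1)$-good by~(a). As $s+1\leq m$, the claim follows.

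Deleting the closed neighbourhood of $s$ pairwise anticomplete anchors from $F$ leaves a member of~$\mathcal F_0$. By the claim and~(b), $V(F)$ is $(m+s)$-good. So we also compute $\opt(K)$ for all $K\in\mathcal K_{m+s}(V(F))$ and return the heaviest set found. \qed
\end{proof}

\subsection{Terminal Sets of Unbounded Size}\label{s-p6}

In this subsection $G$ is $(sP_1+P_6)$-free. We normalize the instance as in~\cite{MPSV23}. If an edge joins two different terminal sets, we reject. Otherwise we contract all edges inside terminal sets. For each terminal set that is now a singleton $\{z\}$, we delete $N[z]$ and discard the set. By Lemma~\ref{l-blob}, the graph stays $(sP_1+P_6)$-free. So we may assume that the terminals form an independent set and that $|Z_i|\geq 2$ for all~$i$. We may also assume that $k\geq 2$.

Let $D$ be an inclusion-wise minimal $Z_i$-set. A {\it leaf} of $D$ is a terminal in $D$ with exactly one neighbour in~$D$. That neighbour is its {\it support}.

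\begin{lemma}\label{l-leaf}
Let $D$ be a minimal $Z_i$-set. For every $v\in D\setminus Z_i$, the set $D\setminus\{v\}$ has at least two components, and each of them contains a leaf of~$D$. In particular, $D$ has a leaf.
\end{lemma}

\begin{proof}
By minimality, $D\setminus\{v\}$ is not connected. Let $C$ be one of its components. Choose $u\in D\setminus Z_i$ and a component $C'\subseteq C$ of $D\setminus\{u\}$ with $C'$ as small as possible. If $C'$ contained a non-terminal~$u'$, then a component of $D\setminus\{u'\}$ that avoids $u$ would be a proper subset of~$C'$. So $C'$ consists of terminals. As terminals are pairwise non-adjacent, $C'$ is a single leaf. Finally, $D\neq Z_i$, because $Z_i$ is not connected. \qed
\end{proof}

\begin{lemma}\label{l-nested}
Let $G$ be $P_6$-free. Consider a non-empty family of pairwise anticomplete $Z_i$-sets, for distinct indices~$i$, all different from~$h$. Then the family has a member $A$ such that every $Z_h$-set anticomplete to $A$ is anticomplete to all members.
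\end{lemma}

\begin{proof}
For each member, consider the collection of $Z_h$-sets anticomplete to it. It suffices to show that these collections form a chain under inclusion. If they do not, there are members $A\supseteq Z_i$ and $B\supseteq Z_j$, a $Z_h$-set $X$ anticomplete to $A$ but not to~$B$, and a $Z_h$-set $Y$ anticomplete to $B$ but not to~$A$. Take $z_i\in Z_i$ and $z_j\in Z_j$. Then $\{z_i\},A,Y,X,B,\{z_j\}$ is an induced $P_6$ in~$G^\circ$, contrary to Lemma~\ref{l-blob}. \qed
\end{proof}

\noindent
Lemma~\ref{l-nested} is a form of the broken-triangle property of Cooper, Jeavons and Salamon~\cite{CJS10}, and the last step of the next proof is their arc consistency argument. We first have to reduce the exponentially many $Z_h$-sets to a short list.

\begin{lemma}\label{l-p6}
{\sc Induced Disjoint Connected Subgraphs} is polynomial-time solvable for $P_6$-free graphs.
\end{lemma}

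\begin{proof}
For each~$h$, let $W_h=V(G)\setminus\bigcup_{i\neq h}N[Z_i]$, and let $U_h$ be the set of vertices of $W_h$ that are adjacent to all of~$Z_h$. We list at most $2n$ minimal $Z_h$-sets, the {\it candidates} for~$h$.
\begin{itemize}
\item For each $v\in U_h$, we list $Z_h\cup\{v\}$.
\item For each vertex $x$ such that one component $C_{h,x}$ of $W_h\setminus(U_h\cup N[x])$ contains~$Z_h$, we list one minimal $Z_h$-set inside $C_{h,x}$.
\end{itemize}

Let $A$ be a minimal $Z_i$-set, and let $D$ be a $Z_h$-set anticomplete to~$A$. We claim that some candidate for $h$ is anticomplete to~$A$. This is clear if $D$ meets~$U_h$. Otherwise, let $z$ be a leaf of $A$ with support~$x$. Then $D\subseteq C_{h,x}$, and we show that all of $C_{h,x}$ is anticomplete to~$A$.

Suppose not, and let $C$ be the component of $C_{h,x}\setminus N[A]$ that contains~$D$. Some vertex $v\in C_{h,x}\cap N(A)$ has a neighbour in~$C$. As $v\notin U_h$, it also has a non-neighbour in $Z_h\subseteq C$. So there is an induced path $c'cv$ with $c,c'\in C$. The vertex $v$ is adjacent to neither $z$ nor~$x$. Hence a shortest path from $v$ to $z$ in $A\cup\{v\}$ has at least four vertices. The two paths together contain an induced~$P_6$. This contradiction proves the claim.

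If there is a solution, then there is one made of minimal sets. By Lemma~\ref{l-nested} and the claim, we can replace its sets by candidates, one at a time. All sets remain minimal during this process.

The algorithm repeatedly removes a candidate for some $i$ if, for some $h\neq i$, no remaining candidate for $h$ is anticomplete to it. This never removes a member of a solution made of candidates, so we reject if a list becomes empty. Otherwise we choose any remaining candidate $D^1$ for index~$1$. Given $D^1,\ldots,D^{h-1}$, let $A$ be the member provided by Lemma~\ref{l-nested}. Some remaining candidate $D^h$ for $h$ is anticomplete to~$A$, and hence to all of $D^1,\ldots,D^{h-1}$. So a solution exists, and we accept. \qed
\end{proof}

\noindent
A reduction from $sP_1+P_6$ to $P_6$ appears in~\cite{MPSV23}. We include a short variant of it.

\begin{lemma}\label{l-sp6}
For every $s\geq 0$, {\sc Induced Disjoint Connected Subgraphs} is polynomial-time solvable for $(sP_1+P_6)$-free graphs.
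\end{lemma}

\begin{proof}
Let $m=s+6$. Suppose that there is a solution, and take one made of minimal sets. The algorithm tries both of the following cases.

\medskip
\noindent
{\bf Case 1.} The sets of the solution have at least $m$ supports in total.\\
We guess leaves $z_1,\ldots,z_m$ with distinct supports $x_1,\ldots,x_m$. For each~$j$ we delete all neighbours of $z_j$ except~$x_j$. The solution survives. An induced $P_6$ in the remaining graph would avoid at least $s$ of the~$x_j$. It would then be anticomplete to the corresponding~$z_j$, which is impossible. So we discard the guess unless the remaining graph is $P_6$-free, and otherwise we apply Lemma~\ref{l-p6}.

\medskip
\noindent
{\bf Case 2.} The sets of the solution have fewer than $m$ supports in total.\\
In each~$D^i$, let $T^i$ be the union of shortest paths from one support to all supports. As $G$ is $P_{2s+6}$-free, the sets $T^i$ have at most $m(2s+6)$ vertices in total. Every $v\in D^i\setminus Z_i$ lies in~$T^i$. Indeed, otherwise $T^i$ lies in one component of $D^i\setminus\{v\}$, and by Lemma~\ref{l-leaf} another component contains a leaf, whose support is then outside~$T^i$. So the solution has a bounded number of non-terminals, and we find it by brute force. \qed
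\end{proof}

\section{The Proofs of Theorems~\ref{t-ell}--\ref{t-mwis}}\label{s-proofs}

We begin with Theorem~\ref{t-mwis}, as it is needed for Theorem~\ref{t-ell}.

\medskip
\noindent
{\it Proof of Theorem~\ref{t-mwis}.}
We may assume that $t\geq 4$. Lemma~\ref{l-pool} gives the first statement. The other two follow from $d\leq\log_2 n$ and from Lemma~\ref{l-vc}(i). \qed

\medskip
\noindent
{\it Proof of Theorem~\ref{t-ell}.}
The hardness part is in~\cite{MPSV23}. Let $H$ be a linear forest, let $G$ be $H$-free, and let $t=2|V(H)|$. Then $G$ is $P_t$-free. Inside any $Z_i$-set, shortest paths from one terminal to the others form a $Z_i$-set of size at most~$t\ell$.

Following~\cite{MPSV23}, let $F$ be the subgraph of $G^\circ$ induced by all $Z_i$-sets of size at most~$t\ell$, for $i=1,\ldots,k$. It has polynomial size, and it is $P_t$-free by Lemma~\ref{l-blob}. For each~$i$, the $Z_i$-sets form a clique of~$F$. We take these cliques as its classes. The instance has a solution if and only if $F$ has an independent set of size~$k$. Now (i) follows from Theorem~\ref{t-mwis}, and (ii) follows from Theorem~\ref{t-mwis} and Lemma~\ref{l-vc}.

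For (iii) it suffices, by Lemma~\ref{l-fs}, to show that $F\in\mathcal F_s$ when $G$ is $(sP_5+P_7)$-free. Suppose that $F$ contains $s$ anchors and a long cross path, all pairwise anticomplete. Consider an end $X$ of one of these paths, say a $Z_i$-set. Classes are cliques, and the path edge at $X$ is a cross edge. So no other vertex of these paths is a $Z_i$-set. Hence, for $z\in Z_i$, the vertex $\{z\}$ of $G^\circ$ is adjacent to $X$ and to no other vertex of these paths. The singletons obtained for different ends belong to different terminal sets and are pairwise anticomplete. Adding one at every end gives an induced $sP_5+P_p$ in $G^\circ$ with $p\geq 7$. This contradicts Lemma~\ref{l-blob}. \qed

\medskip
\noindent
{\it Proof of Theorem~\ref{t-sets}.}
If $H\ssi sP_1+P_6$ for some~$s$, we use Lemma~\ref{l-sp6}. Otherwise $H$ is covered by the second classification of~\cite{MPSV23}, stated in Section~\ref{s-intro}, and $H$ is not an induced subgraph of any $sP_1+P_5$. So the problem is polynomial-time solvable if $H\ssi sP_1+P_3+P_4$ for some~$s$, and \NP-complete if not. \qed

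\section{Future Work}\label{s-con}

Is {\sc Induced Disjoint Paths} polynomial-time solvable on $H$-free graphs for every linear forest~$H$? We have not settled this question. After Theorem~\ref{t-ell}, the minimal open cases are $H=P_8$ and $H=2P_6$. A positive answer would follow from a polynomial-time algorithm for MWIS on $P_t$-free graphs for every~$t$, which also remains open.

Lemma~\ref{l-regions} holds for all $P_t$-free graphs, with constants that depend only on~$t$. The only superpolynomial ingredient of our algorithm is the number of threshold sets in Lemma~\ref{l-pool}. By Lemma~\ref{l-vc}, this number is polynomial unless the clique number is unbounded. It would therefore be interesting to know whether the small sets that the proof actually uses can be covered by a polynomial family in the presence of large cliques.

\begin{thebibliography}{99}

\bibitem{ACPRT24}
Abrishami, T., Chudnovsky, M., Pilipczuk, M., Rz\k{a}\.zewski, P., Thomass\'e, S.: Induced subgraphs of bounded treewidth and the container method. SIAM J. Comput. 53 (2024)

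\bibitem{Bi91}
Bienstock, D.: On the complexity of testing for odd holes and induced odd paths. Discrete Math. 90 (1991)

\bibitem{BLT14}
Bousquet, N., Lagoutte, A., Thomass\'e, S.: Clique versus independent set. Eur. J. Comb. 40 (2014)

\bibitem{BLM25}
Brandst\"adt, A., Lozin, V., Mosca, R.: Independent sets of maximum weight beyond claw-free graphs and related problems. Theor. Comput. Sci. (2025)

\bibitem{BM18}
Brandst\"adt, A., Mosca, R.: Maximum weight independent set for $\ell$claw-free graphs in polynomial time. Discrete Appl. Math. 237 (2018)

\bibitem{CCKPR25}
Chudnovsky, M., Czy\.zewska, J., Kluk, K., Pilipczuk, M., Rz\k{a}\.zewski, P.: Sparse induced subgraphs in $P_7$-free graphs of bounded clique number. Proc. ISAAC 2025

\bibitem{CR26}
Chudnovsky, M., Rz\k{a}\.zewski, P.: Max Weight Independent Set in graphs with no long claws nor large induced bicliques. arXiv:2611.00411 (2026)

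\bibitem{CJS10}
Cooper, M.C., Jeavons, P.G., Salamon, A.Z.: Generalizing constraint satisfaction on trees: hybrid tractability and variable elimination. Artif. Intell. 174 (2010)

\bibitem{Fa89}
Farber, M.: On diameters and radii of bridged graphs. Discrete Math. 73 (1989)

\bibitem{Fe89}
Fellows, M.R.: The Robertson--Seymour theorems: a survey of applications. Contemp. Math. 89 (1989)

\bibitem{GLMN26}
Galby, E., de Lima, P.T., Munaro, A., Nikabadi, A.: Odd Cycle Transversal on $H$-free graphs. arXiv:2609.30900 (2026)

\bibitem{GL20}
Gartland, P., Lokshtanov, D.: Independent set on $P_k$-free graphs in quasi-polynomial time. Proc. FOCS 2020

\bibitem{GKPP22}
Grzesik, A., Klimo\v{s}ov\'a, T., Pilipczuk, M., Pilipczuk, M.: Polynomial-time algorithm for maximum weight independent set on $P_6$-free graphs. ACM Trans. Algorithms 18 (2022)

\bibitem{Gy87}
Gy\'arf\'as, A.: Problems from the world surrounding perfect graphs. Zastos. Mat. 19 (1987)

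\bibitem{HS26}
Hajebi, S., Spirkl, S.: Preprint, arXiv:2605.01223 (2026)

\bibitem{LLS01}
Li, Y., Long, P.M., Srinivasan, A.: Improved bounds on the sample complexity of learning. J. Comput. Syst. Sci. 62 (2001)

\bibitem{LVV14}
Lokshtanov, D., Vatshelle, M., Villanger, Y.: Independent set in $P_5$-free graphs in polynomial time. Proc. SODA 2014

\bibitem{LM12}
Lozin, V.V., Mosca, R.: Maximum regular induced subgraphs in $2P_3$-free graphs. Theor. Comput. Sci. 460 (2012)

\bibitem{MPSV23}
Martin, B., Paulusma, D., Smith, S., van Leeuwen, E.J.: Induced disjoint paths and connected subgraphs for $H$-free graphs. Algorithmica 85, 2580--2604 (2023); arXiv:2202.11595

\bibitem{Mi80}
Minty, G.J.: On maximal independent sets of vertices in claw-free graphs. J. Comb. Theory Ser. B 28 (1980)

\bibitem{MY16}
Moran, S., Yehudayoff, A.: Sample compression schemes for VC classes. J. ACM 63 (2016)

\bibitem{NT01}
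Nakamura, D., Tamura, A.: A revision of Minty's algorithm for finding a maximum weight stable set of a claw-free graph. J. Oper. Res. Soc. Japan 44 (2001)

\bibitem{NR26}
Nikabadi, A., Rz\k{a}\.zewski, P.: Induced packing treewidth. arXiv:2607.07595 (2026)

\bibitem{PPR22}
Paesani, G., Paulusma, D., Rz\k{a}\.zewski, P.: Feedback Vertex Set and Even Cycle Transversal for $H$-free graphs: finding large block graphs. SIAM J. Discrete Math. 36 (2022)

\bibitem{PPR21}
Pilipczuk, M., Pilipczuk, M., Rz\k{a}\.zewski, P.: Quasi-polynomial-time algorithm for independent set in $P_t$-free graphs via shrinking the space of induced paths. Proc. SOSA 2021

\bibitem{Sa72}
Sauer, N.: On the density of families of sets. J. Comb. Theory Ser. A 13 (1972)

\bibitem{VC71}
Vapnik, V.N., Chervonenkis, A.Ya.: On the uniform convergence of relative frequencies of events to their probabilities. Theory Probab. Appl. 16 (1971)

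\end{thebibliography}

\end{document}
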